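\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\term}[1]{\boldsymbol{#1}}
\newcommand{\Om}{\Omega}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\W}{W}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Transcendence Degree in Positive Characteristic]{Transcendence Degree in Positive Characteristic -- A Root-Jacobian Criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a criterion for algebraic independence in characteristic $p$ that consists of ordinary rank computations, separated by the extraction of $p$-th roots of power series. Its first $\ell+1$ rounds can be carried out in randomized time polynomial in $p^\ell$ and in the size $s$ of the input circuits.

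This has two consequences over every finite field. The transcendence degree of $n$-variate polynomials with inseparability exponent $t$ can be computed in time $\poly(s,t)$, where the previous bound was $\poly(s,\binom{n+t}{t})$. With no assumption on $t$, the transcendence degree of polynomials of degree $\delta$ can be approximated within a factor $1-\varepsilon$ in time $\poly(s,\delta^{1/\varepsilon})$.

We also show that blackbox algorithms cannot avoid a polynomial dependence on $t$, and we construct quasi-polynomial hitting-sets for compositions of sparse polynomials of bounded transcendence degree in small characteristic. Exact computation in polynomial time for unrestricted $t$ remains open.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field. A tuple $\term f=(f_1,\dots,f_m)$ in $k[x_1,\dots,x_n]$ is \emph{algebraically independent} if it satisfies no nontrivial polynomial relation over $k$. The largest size $r$ of an independent subtuple is its \emph{transcendence degree}. We study the computation of $r$ when the $f_j$ have degree at most $\delta$ and are given by arithmetic circuits of total size $s$.

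In characteristic zero, and in characteristic $p>\delta^r$, the number $r$ is the rank of the Jacobian matrix, so one random evaluation finds it \cite{DGW09,BMS13}. This fact underlies constructions of extractors \cite{DGW09} and of hitting-sets \cite{BMS13,ASSS16}. In small characteristic, inseparability can make the rank too small.

Mittmann, Saxena and Scheiblechner \cite{MSS14} gave the first Jacobian-type criterion for all $p$. It concerns the coefficients of a $p$-adic \emph{Witt-Jacobian} polynomial, and it places independence testing in $\mathrm{NP}^{\#\mathrm P}$. Later work has followed two lines. The complexity class was lowered to $\mathrm{AM}\cap\mathrm{coAM}$ by Guo, Saxena and Sinhababu \cite{GSS19}, and then to $\mathrm{NISZK}$ by Forbes and Staicu \cite{FS26}. These bounds come from counting points and provide no fast algorithm. On the algorithmic side, Garg and Saxena \cite{GS20} compute $r$ in time polynomial in $\delta^r$. Pandey, Saxena and Sinhababu \cite{PSS18} found a criterion that can be tested in time $\poly(s,\binom{n+t}{t})$, where $t\le\delta^r$ measures the inseparability. This is polynomial for constant $t$, but exponential for $t$ as small as $n$.

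In this paper the dependence on $t$ becomes polynomial. Moreover, stopping our procedure early gives a polynomial-time approximation scheme for $r$, valid for all circuits of polynomial degree in every characteristic.

An example shows the idea. The Jacobian of $f_1=x_1x_2$ and $f_2=x_1^{p+1}x_2$ has rank one. Consider the increments $G_j=f_j(\term x+\term u)-f_j(\term x)$. Solve $G_1=0$ for $u_2$ and substitute the solution into $G_2$. The result is $x_1x_2u_1^p$, which is a $p$-th power once we allow $p$-th roots of the coefficients. Its root $(x_1x_2)^{1/p}u_1$ has a nonzero linear part, and this supplies the missing unit of rank. In general one has to repeat these steps. The main difficulty is to do so without ever expanding a multivariate series.

\subsection{Main results}

Let $k$ be a perfect field of characteristic $p$, and write $[n]:=\{1,\dots,n\}$. Put $L:=k(\term x)$ and $K:=k(\term f)$. Let $\Lambda:=\bigcup_i L^{1/p^i}$ be the perfect closure of $L$.

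{\bf [Inseparability exponent]} Let $t=t(\term f)$ be the least power of $p$ such that the field $KL^t=k(\term f,x_1^t,\dots,x_n^t)$ is separable over $K$. For $r=n$ this is the parameter called inseparable degree in \cite{PSS18}.

{\bf [Root-Jacobian]} Start from the tuple
\[
G^{(0)}:=\bigl(f_j(\term x+\term u)-f_j(\term x)\bigr)_{j\in[m]}
\]
of series in $\Lambda[[u_1,\dots,u_n]]$. Round $i=0,1,\dots$ receives a tuple $G^{(i)}$ of series without constant term and does the following.
\begin{enumerate}[(1)]
\item Form the matrix $J_i$ of the linear parts of $G^{(i)}$, the \emph{$i$-th root-Jacobian}. Choose an invertible submatrix of maximal size. Its rows and columns are the \emph{pivots}.
\item Set the pivot series to zero, solve for the pivot variables, and substitute the solution into the other series.
\item Let $G^{(i+1)}$ consist of the $p$-th roots of these other series.
\end{enumerate}
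Series and variables keep their original indices. Define $\rho_\ell:=\rk J_0+\dots+\rk J_\ell$.

\begin{thm}[Root-Jacobian criterion]\label{thm:criterion}
Let $\term f$ have transcendence degree $r$ and degree at most $\delta\ge1$. The roots in step (3) always exist. For every $\ell\ge0$ and every choice of pivots:
\begin{enumerate}[(a)]
\item The $\rho_\ell$ polynomials $f_j$ indexed by the pivot rows of rounds $0,\dots,\ell$ are algebraically independent.
\item We have $\rho_\ell=r$ if and only if $p^\ell\ge t$.
\item We have $\sum_{i=0}^\ell(r-\rho_i)\le r\log_p\delta$. Hence $t\le\delta^r$, and
\[
\rho_\ell\ \ge\ \Bigl(1-\frac{\log_p\delta}{\ell+1}\Bigr)\,r .
\]
\end{enumerate}
In particular, for $p^\ell\ge t$, the tuple $\term f$ is independent if and only if $\rho_\ell=m$.
\end{thm}

The matrix $J_0$ is the classical Jacobian. The level $\ell=\lfloor r\log_p\delta\rfloor$ of \cite[Theorem 1]{MSS14} always suffices here, but a much lower level often does. For $(x_1^p,\dots,x_n^p)$ we need $\ell=1$, whereas the Witt-Jacobian needs $\ell=n$. The main gain is that the criterion can be evaluated quickly.

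\begin{thm}[Upper bound]\label{thm:upper}
Let $k=\F_q$, and let $\term f$ be given by circuits of total size $s\ge n+m$. Given $\ell$, a randomized algorithm finds an algebraically independent subtuple of size $\rho_\ell$ in time $\poly(s,p^\ell,\log q)$, with probability at least $3/4$. Consequently, with the same probability:
\begin{enumerate}[(a)]
\item Given $\tau\ge t$, it finds a transcendence basis of $\term f$ in time $\poly(s,\tau,\log q)$.
\item Given a degree bound $\delta$ and $\varepsilon>0$, it finds an independent subtuple of size at least $(1-\varepsilon)r$ in time $\poly(s,\delta^{1/\varepsilon},\log q)$.
\end{enumerate}
\end{thm}

The degrees of these running-time polynomials are absolute constants. Part (a) allows exponential degree and contains the polynomial-time cases of \cite{PSS18} and \cite{GS20}. To test independence, the bound $\tau\ge t$ needs to hold only for independent inputs, since $\rho_\ell<m$ for all dependent ones.

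Part (b) makes no assumption on separability. We know of no earlier constant-factor approximation for polynomial degree in small characteristic. The deterministic scheme of \cite{BBJP19} treats bounded degree and relies on the classical Jacobian criterion.

Our algorithm is blackbox in the following sense. It accesses $\term f$ only by evaluating it at points with coordinates in finite-dimensional commutative $k$-algebras. Call the sum of the dimensions of these algebras, over all queries, the \emph{query size}. In part (a) the query size is $\poly(n,m,\tau,\log\delta)$. The dependence on $\tau$ is optimal up to the exponent.

\begin{thm}[Blackbox lower bound]\label{thm:lower}
Let $\tau\ge2$ be a power of $p$, and let $k=\F_q$ with $q\ge100\tau^2$. Suppose a blackbox algorithm decides, with error at most $1/3$, the independence of all pairs $\term f$ in $k[x_1,x_2]$ of degree at most $\tau^3$ with $t(\term f)\le\tau$. Then its worst-case query size exceeds $\tau$.
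\end{thm}

Finally we turn to identity testing for $C(\term f)$, where each $f_j$ is $s$-sparse, that is, has at most $s$ terms. For constant $r$, hitting-sets of polynomial size are known in zero or large characteristic \cite{BMS13}, and for bounded inseparability \cite{CS18}. For polylogarithmic $\delta$, see also \cite{KS17,PSS18}. The construction of \cite[Theorem 3]{MSS14} needs none of these assumptions, but it takes time $\poly((nd)^r,(\delta rs)^{r^2s})$ for total degree $d$. Its authors ask whether the exponential dependence on $s$ can be improved. For small $p$ it can.

\begin{thm}[Hitting-set]\label{thm:hitting}
Let $k=\overline{\F}_p$, let $n,d,r,s\ge1$ and let $\delta\ge2$. In time
\[
(2nd)^{O(r)}\cdot(2s)^{O(r^2p\log_p\delta)}
\]
one can deterministically construct a set $\cH\subset k^n$ with the following property. If $\term f$ is a tuple of $s$-sparse polynomials of degree at most $\delta$ and transcendence degree at most $r$, and $C\in k[y_1,\dots,y_m]$ is such that $C(\term f)$ is nonzero of degree at most $d$, then $C(\term f)$ is nonzero at some point of $\cH$.
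\end{thm}

This bound is quasi-polynomial whenever $r$ and $p$ are polylogarithmic, in particular for constant $r$ over $\F_2$.

\subsection{Our approach}

For Theorem \ref{thm:criterion} we adjoin the $p^i$-th roots of all $f_j$ to $L$, and we show that $\rho_i$ is the rank of the differentials of these roots. The same rank governs the degree of the next field in the tower. A B\'ezout-type bound then limits how long it can stay below $r$. The field theory involved is classical. Towers of this kind go back to Mac Lane, Pickert and Kraft \cite{Mac39,Pic49,Kra70}. Frobenius twists are used to repair tangent spaces in the theory of algebraic matroids \cite{BDP18}. Taylor expansion at a generic point is also the starting point of \cite{PSS18}.

The new ingredient in Theorem \ref{thm:upper} is the representation of $G^{(i)}$. We store only a procedure that evaluates it on univariate truncated series. Each round wraps this procedure in a Newton iteration. Forming the Jacobian in each iteration would cost a factor $n$ per round, hence $n^\ell$ in total. We avoid this by solving the linear systems through further calls to the same procedure, most of them at low precision. Elimination then costs a factor of only $20$ per round. Newton iteration and divide-and-conquer solving over power series are standard tools, see \cite{vdH02}. Nested implicit functions also occur in Lecerf's deflation \cite{Lec02}. Its cost depends on the multiplicity of the solution, which in our setting can be $t^n$.

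Theorem \ref{thm:lower} uses the fact that a $\tau$-th power is blind to nilpotents in a small algebra. Theorem \ref{thm:hitting} follows the specialization argument of \cite{MSS14}. The additional observation is that most terms of the Witt-Jacobian vanish modulo the relevant power of $p$.

\subsection{Organization}

After the preliminaries in \S\ref{sec:prelim}, we prove Theorem \ref{thm:criterion} in \S\ref{sec:criterion}. Theorems \ref{thm:upper}, \ref{thm:lower} and \ref{thm:hitting} are proved in \S\ref{sec:upper}, \S\ref{sec:lower} and \S\ref{sec:hitting}. Open questions are collected in \S\ref{sec:discussion}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Transcendence degree}

We use the following Perron-type bound, which holds over any field.

\begin{thm}[Degree bound {\cite[Theorem 4]{MSS14}}]\label{thm:degree}
If $g_1,\dots,g_n\in k[x_1,\dots,x_n]$ are algebraically independent, then $[k(\term x):k(\term g)]\le\prod_j\deg g_j$.
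\end{thm}

\subsection{Differentials and separability}

A finitely generated field extension is \emph{separable} if it is finite separable over the subfield generated by some transcendence basis. Such a basis is called \emph{separating}. For a field $M\supseteq k$, let $\Om_M$ be the $M$-vector space of K\"ahler differentials over $k$. The following facts are standard, see \cite[\S16.5]{Eis95} and \cite[\S26]{Mat86}.

\begin{lem}[Differentials]\label{lem:diff}
Let $M$ be finitely generated of transcendence degree $n$ over the perfect field $k$, and let $a_1,\dots,a_h,b\in M$.
\begin{enumerate}[(a)]
\item We have $\dim\Om_M=n$. The $da_j$ form a basis of $\Om_M$ if and only if the $a_j$ form a separating transcendence basis of $M/k$.
\item The span of the $da_j$ has dimension at most $\trdeg_k k(\term a)$, with equality if and only if $M/k(\term a)$ is separable.
\item The differential $db$ lies in this span if and only if $b\in M^p(\term a)$.
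\end{enumerate}
\end{lem}

\subsection{Implicit functions}

Let $\Phi'(\term v,\term w)$ be a tuple of $|\term v|$ power series over a field, without constant terms. If $\partial_{\term v}\Phi'(0)$ is invertible, there is a unique tuple $\psi(\term w)$ of series without constant terms such that $\Phi'(\psi(\term w),\term w)=0$. This holds in every characteristic and gives step (2) its meaning.

\section{The root-Jacobian criterion}\label{sec:criterion}

We first study a sequence of ranks defined by differentials. Then we identify these ranks with the $\rho_i$.

\subsection{The abstract ranks}

Put
\[
\varphi_{j,i}:=f_j^{1/p^i},\qquad M_i:=L(\varphi_{1,i},\dots,\varphi_{m,i})\subset\Lambda .
\]
Let $r_i$ be the dimension of the span of $d\varphi_{1,i},\dots,d\varphi_{m,i}$ in $\Om_{M_i}$.

\begin{lem}[Separability]\label{lem:sep}
We have $r_i\le r$, with equality if and only if $KL^{p^i}$ is separable over $K$.
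\end{lem}
\begin{proof}
The $p^i$-th power map sends the extension $M_i/k(\varphi_{1,i},\dots,\varphi_{m,i})$ isomorphically onto $KL^{p^i}/K$. Apply Lemma \ref{lem:diff}(b).
\end{proof}

\begin{lem}[Next field]\label{lem:next}
Suppose that the $d\varphi_{j,i}$ with $j\in P$ span all the $d\varphi_{j,i}$. Then
\[
M_{i+1}^p=M_i^p[\varphi_{j,i}:j\in P]\quad\text{and}\quad M_{i+1}=M_i(\varphi_{j,i+1}:j\in P).
\]
In particular $[M_{i+1}:M_i]\le p^{r_i}$.
\end{lem}
\begin{proof}
By definition $M_{i+1}^p=M_i^p(\varphi_{1,i},\dots,\varphi_{m,i})$. By Lemma \ref{lem:diff}(c), the generators indexed by $P$ suffice. They are algebraic over $M_i^p$, so the ring they generate is already a field. Taking $p$-th roots gives the second equation. For the degree bound, choose $P$ of size $r_i$.
\end{proof}

\begin{lem}[Total deficiency]\label{lem:deficiency}
For all $\ell\ge0$ we have $\sum_{i=0}^\ell(r-r_i)\le r\log_p\delta$.
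\end{lem}
\begin{proof}
Choose $r$ independent polynomials among the $f_j$, and complete them by $n-r$ variables to a transcendence basis of $L/k$. This basis generates a field $E$ with $[L:E]\le\delta^r$, by Theorem \ref{thm:degree}. Adjoining to $E$ the $p^{\ell+1}$-th roots of the $r$ chosen polynomials gives an extension of degree $p^{(\ell+1)r}$ contained in $M_{\ell+1}$. Since $M_0=L$, Lemma \ref{lem:next} yields
\[
p^{(\ell+1)r}\le[M_{\ell+1}:E]\le\delta^r\,p^{r_0+\dots+r_\ell}.\qedhere
\]
\end{proof}

\subsection{The explicit ranks}

Let $P_i\subseteq[m]$ be the set of pivot rows of the rounds before round $i$. Let $V_i\subseteq[n]$ index the variables that remain at the start of round $i$, and put $R_i:=\Lambda[[u_c:c\in V_i]]$. Thus $P_0=\emptyset$, $V_0=[n]$ and $|P_{i+1}|=\rho_i$.

\begin{lem}[Descent]\label{lem:descent}
For every $i\ge0$, the tuple $G^{(i)}$ is defined, and there is a ring homomorphism $T_i\colon M_i\to R_i$ with the following properties.
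\begin{enumerate}[(i)]
\item For all $a\in M_i$, the constant term of $T_i(a)$ is $a$.
\item The elements $x_c$ for $c\in V_i$, together with $\varphi_{j,i}$ for $j\in P_i$, form a separating transcendence basis $B_i$ of $M_i/k$.
\item We have $T_i(x_c)=x_c+u_c$ for $c\in V_i$, and
\[
T_i(\varphi_{j,i})=\begin{cases}\varphi_{j,i}&\text{if }j\in P_i,\\ \varphi_{j,i}+G^{(i)}_j&\text{if }j\notin P_i.\end{cases}
\]
\end{enumerate}
Moreover, $\rho_i=r_i$.
\end{lem}
\begin{proof}
For $i=0$ take $T_0(a):=a(\term x+\term u)$. This is defined on all of $L$, because nonzero polynomials are sent to units. Now assume (i)--(iii) for $i$. We prove $\rho_i=r_i$, and then (i)--(iii) for $i+1$.

\emph{The rank.} Fix $c\in V_i$. By (i), taking the coefficient of $u_c$ in $T_i(a)$ is a derivation $M_i\to\Lambda$. It vanishes on the perfect field $k$. By (iii), it takes the value $1$ on $x_c$ and $0$ on the rest of $B_i$. By (ii), it therefore returns the coordinate of $da$ at $dx_c$ in the basis $dB_i$.

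Hence row $j$ of $J_i$ lists the coordinates of $d\varphi_{j,i}$ modulo the span of the $d\varphi_{j',i}$ with $j'\in P_i$. It follows that $r_i=|P_i|+\rk J_i=\rho_i$.

\emph{The new basis.} The pivot submatrix is invertible and of maximal size. So the $d\varphi_{j,i}$ with $j\in P_{i+1}$ span all the $d\varphi_{j,i}$, and together with the $dx_c$, $c\in V_{i+1}$, they form a basis of $\Om_{M_i}$. By Lemma \ref{lem:diff}(a), $M_i$ is finite separable over
\[
k(x_c,\ \varphi_{j,i}\ :\ c\in V_{i+1},\ j\in P_{i+1}).
\]
Adjoin the $\varphi_{j,i+1}$, $j\in P_{i+1}$, to both fields. By Lemma \ref{lem:next} the larger one becomes $M_{i+1}$. This gives (ii) for $i+1$.

\emph{The roots.} Let $\sigma\colon R_i\to R_{i+1}$ be the substitution of step (2), and put $T':=\sigma\circ T_i$. The map $\sigma$ preserves constant terms and kills the pivot series. Thus $T'(\varphi_{j,i})=\varphi_{j,i}$ for all $j\in P_{i+1}$. These constants are $p$-th powers in $\Lambda$. The first equation of Lemma \ref{lem:next} now shows
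\[
T'(M_{i+1}^p)\subseteq R_{i+1}^p .
\]
In particular, for $j\notin P_{i+1}$, the series $\sigma(G^{(i)}_j)=T'(\varphi_{j,i})-\varphi_{j,i}$ is a $p$-th power. So step (3) can be carried out.

Define $T_{i+1}(a):=T'(a^p)^{1/p}$. This is a ring homomorphism, because Frobenius is an isomorphism from $R_{i+1}$ onto $R_{i+1}^p$. It satisfies (i) and agrees with $T'$ on $M_i$, so it sends $x_c$ to $x_c+u_c$ for $c\in V_{i+1}$. Finally, $T_{i+1}(\varphi_{j,i+1})=T'(\varphi_{j,i})^{1/p}$, which gives the rest of (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Lemma \ref{lem:descent} shows that the roots exist, and its part (ii) for $i=\ell+1$ gives (a). The sequence $\rho_i=r_i$ is nondecreasing and bounded by $r$. By Lemma \ref{lem:deficiency} it reaches $r$. By Lemma \ref{lem:sep} it first does so when $p^i=t$. This proves (b).

The first inequality in (c) is Lemma \ref{lem:deficiency}. Every $i$ with $p^i<t$ contributes at least $1$ to the sum, so $t\le\delta^r$. Every term of the sum is at least $r-\rho_\ell$, which gives the last inequality.
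\end{proof}

\begin{rem}\label{rem:sharp}
Part (c) is sharp. The polynomials $y_j=x_{j+1}-x_j^p$ for $j<b$, together with $x_b^p$, generate the field $k(\term y,x_1^{p^b})$. So $\rho_i=b-1$ for $i<b$. For any number of copies in disjoint variables, all inequalities in (c) other than $t\le\delta^r$ are equalities at $\delta=p$ and $\ell=b-1$. For one copy, $t=\delta^r$ as well.
\end{rem}

\section{Independence testing: Proving Theorem \ref{thm:upper}}\label{sec:upper}

We first describe an algorithm that computes with elements of $\Lambda$ at unit cost. Afterwards we replace $\term x$ by a random point.

\subsection{Evaluation on arcs}

An \emph{arc} is a tuple $\gamma$ of elements of $z\Lambda[[z]]$. If $\Phi$ is a tuple of power series, then $\Phi(\gamma)\bmod z^N$ depends only on $\gamma\bmod z^N$. We call $N$ the \emph{precision}. A truncated arc is padded with zeros whenever more coefficients are needed.

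An arithmetic operation, a $p$-th root and a zero test in $\Lambda$ each cost $1$. A \emph{query}, which returns $\term f(\term x+\gamma)\bmod z^N$, costs $N^2$. An \emph{evaluator of cost $C$} for $\Phi$ is a procedure that, for every $N\ge1$ and every arc $\gamma$, computes $\Phi(\gamma)\bmod z^N$ at cost at most $CN^2$.

Put $\nu:=n+m$. All tuples below have length at most $\nu$, and all constants hidden by $O(\cdot)$ are absolute.

\begin{lem}[Elimination]\label{lem:elim}
Let $\Phi=(\Phi',\Phi'')$ be a tuple of series in $(\term v,\term w)$ without constant terms. Suppose that $A:=\partial_{\term v}\Phi'(0)$ is invertible and that $A^{-1}$ is known. Let $\psi(\term w)$ be the implicit function defined by $\Phi'$. From an evaluator of cost $C$ for $\Phi$ one obtains an evaluator of cost $20C+O(\nu^2)$ for $\Phi''(\psi(\term w),\term w)$.
\end{lem}
\begin{proof}
Fix an arc $\gamma$ for $\term w$, and assume first that $N$ is a power of two. For an arc $\eta$ for $\term v$, write
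\[
E(\eta):=\Phi'(\eta,\gamma),\qquad D_\eta:=\partial_{\term v}\Phi'(\eta,\gamma).
\]
Then $D_\eta\equiv A\pmod z$. For $h\ge1$ and any vector $\xi$ over $\Lambda[[z]]$, Taylor expansion gives
\begin{equation}\label{eq:taylor}
E(\eta+z^h\xi)\equiv E(\eta)+z^hD_\eta\xi\pmod{z^{2h}}.
\end{equation}

\emph{Linear systems.} Suppose that $E(\eta)\bmod z^{2H}$ is known. Let $h\le H$ be a power of two. By \eqref{eq:taylor}, one evaluation at precision $2h$ yields the product $D_\eta\xi\bmod z^h$. This costs $4Ch^2+O(\nu h)$, and the matrix $D_\eta$ is never formed.

We solve $D_\eta\xi\equiv b\pmod{z^h}$ recursively. For $h=1$, return $A^{-1}b(0)$. For $h\ge2$, find $\xi_0$ with $D_\eta\xi_0\equiv b\pmod{z^{h/2}}$, and compute $D_\eta\xi_0\bmod z^h$. Then find $\xi_1$ with
\[
D_\eta\xi_1\equiv z^{-h/2}(b-D_\eta\xi_0)\pmod{z^{h/2}},
\]
and return $\xi_0+z^{h/2}\xi_1$. The cost $S(h)$ satisfies $S(1)=O(\nu^2)$ and
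\[
S(h)\le2S(h/2)+4Ch^2+O(\nu h).
\]
Since $\sum_{j\ge0}2^j(h/2^j)^2=2h^2$, we get $S(h)\le(8C+O(\nu^2))h^2$.

\emph{Newton iteration.} The arc $\eta=0$ satisfies $E(\eta)\equiv0\pmod z$. Suppose that $E(\eta)\equiv0\pmod{z^H}$. Compute $E(\eta)\bmod z^{2H}$, solve
\[
D_\eta\xi\equiv-z^{-H}E(\eta)\pmod{z^H},
\]
and replace $\eta$ by $\eta+z^H\xi$. By \eqref{eq:taylor}, we now have $E(\eta)\equiv0\pmod{z^{2H}}$. This step costs $(12C+O(\nu^2))H^2$. The squares of $H=1,2,4,\dots,N/2$ sum to less than $N^2/3$. So we reach $E(\eta)\equiv0\pmod{z^N}$ at cost $(4C+O(\nu^2))N^2$.

As $A$ is invertible, \eqref{eq:taylor} shows that $E(\eta)=E(\eta)-E(\psi(\gamma))$ has the same order in $z$ as $\eta-\psi(\gamma)$. Hence $\eta\equiv\psi(\gamma)\pmod{z^N}$. One more evaluation gives $\Phi''(\eta,\gamma)\bmod z^N$, for a total cost of $(5C+O(\nu^2))N^2$.

For general $N$, round up to a power of two. This multiplies the bound by at most $4$.
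\end{proof}

\begin{lem}[Roots]\label{lem:root}
Suppose that $\Psi=\Theta^p$ componentwise. From an evaluator of cost $C$ for $\Psi$ one obtains an evaluator of cost $p^2(C+O(\nu))$ for $\Theta$.
\end{lem}
\begin{proof}
Evaluate $\Psi(\gamma)=\Theta(\gamma)^p$ at precision $pN$. For $j<N$, the coefficient of $z^j$ in $\Theta(\gamma)$ is the $p$-th root of the coefficient of $z^{pj}$ in $\Psi(\gamma)$.
\end{proof}

\begin{lem}[Generic run]\label{lem:generic}
Starting from the elements $x_1,\dots,x_n$, the pivots of rounds $0,\dots,\ell$ can be computed at cost $T=O(\nu^3p^{7\ell})$.
\end{lem}
\begin{proof}
A query provides an evaluator of cost $C_0=O(\nu)$ for $G^{(0)}$. Suppose we have an evaluator of cost $C_i$ for $G^{(i)}$. Column $c$ of $J_i$ is obtained at precision $2$, from the arc with $u_c=z$ and all other coordinates zero. Gaussian elimination then finds the pivots and the inverse of the pivot submatrix at cost $O(\nu^3)$.

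Lemmas \ref{lem:elim} and \ref{lem:root} give an evaluator for $G^{(i+1)}$ of cost
\[
C_{i+1}\le20p^2C_i+O(p^2\nu^2).
\]
Hence $C_i=O(\nu^2(20p^2)^i)$, and $20p^2\le p^7$. Summing $4nC_i+O(\nu^3)$ over $i\le\ell$ proves the claim.
\end{proof}

\subsection{Passing to a random point}

Now let $k=\F_q$. The procedure of Lemma \ref{lem:generic} can also be run over a finite extension $k'/k$, with a point $\alpha\in(k')^n$ in place of $\term x$. At a special point, the series passed to Lemma \ref{lem:root} need not be $p$-th powers. The procedure still reads off the prescribed coefficients, so it is well defined and obeys the same cost bound $T$.

\begin{lem}[Specialization]\label{lem:special}
Put $\Delta:=\max\{\delta,p\}$. For uniformly random $\alpha\in(k')^n$, the run at $\alpha$ returns the same pivots as the generic run, except with probability at most $(T+1)\Delta^T/|k'|$.
\end{lem}
\begin{proof}
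We claim that after $j$ operations or queries of the generic run, all values obtained so far can be written as $(a_\mu/b)^{1/p^h}$. Here $h$ and $b\ne0$ are common to all values, and $a_\mu,b\in k[\term x]$ have degree at most $\Delta^j$. Initially $h=0$ and $b=1$. The representation is updated as follows.
\begin{itemize}
\item For a sum, difference or product, replace $b$ by $b^2$.
\item For a division by the value with numerator $a_\mu$, replace $b$ by $ba_\mu$.
\item For a $p$-th root, replace $h$ by $h+1$ and $b$ by $b^p$.
\item For a query, replace $b$ by $b^\delta$. This works because each returned coefficient is a polynomial over $k$ of degree at most $\delta$ in earlier values.
\end{itemize}
In each case the degree bound grows by a factor of at most $\Delta$. This proves the claim.

Take the representation at the end of the run. Call $\alpha$ \emph{good} if it is not a zero of $b$, nor of the numerator of any nonzero value that was tested or used as a divisor. This involves at most $T+1$ nonzero polynomials of degree at most $\Delta^T$. By the Schwartz--Zippel lemma \cite{Sch80}, $\alpha$ is good except with the stated probability.

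Let $\alpha$ be good. Since $k'$ is perfect, evaluation at $\alpha$ extends to a ring homomorphism from $\bigcup_h k[\term x,b^{-1}]^{1/p^h}$ to $k'$. This ring contains all values of the generic run. The homomorphism commutes with $p$-th roots and with queries, and it preserves the outcomes of all zero tests and divisions. By induction, the run at $\alpha$ is the image of the generic run.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
We may take $\delta\le2^s$. Let $k'$ be the smallest extension of $k$ with $|k'|\ge8(T+1)\Delta^T$. Its degree over $k$ is $O(T\log(2\delta))$. It can be constructed in randomized polynomial time, with failure probability at most $1/8$, by sampling an irreducible polynomial.

Run the procedure at a random $\alpha\in(k')^n$, and output the $f_j$ indexed by the pivot rows. The output is correct with probability at least $3/4$, by Lemma \ref{lem:special} and Theorem \ref{thm:criterion}(a).

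A query is answered by evaluating the circuits over $k'[z]/(z^N)$, which takes $O(sN^2)$ operations in $k'$. A $p$-th root in $k'$ is a power with exponent $|k'|/p$. So we perform $O(sT)$ operations, each in time $\poly(\log|k'|)$. The total time is $\poly(s,p^\ell,\log q)$, and the query size is at most $T\,[k':k]$.

For (a), take $\ell=\lfloor\log_p\tau\rfloor$. As $t$ is a power of $p$, we have $t\le p^\ell\le\tau$, and Theorem \ref{thm:criterion}(b) applies. For (b), take $\ell=\lfloor\varepsilon^{-1}\log_p\delta\rfloor$. Then $p^\ell\le\delta^{1/\varepsilon}$ and $\log_p\delta<\varepsilon(\ell+1)$, so Theorem \ref{thm:criterion}(c) applies.
\end{proof}

\section{Blackbox testing: Proving Theorem \ref{thm:lower}}\label{sec:lower}

In this section a \emph{random polynomial} is uniformly distributed among the polynomials over $k$ of degree less than $\tau$.

\begin{lem}[Interpolation]\label{lem:interp}
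Let $\mathfrak m_1,\dots,\mathfrak m_h$ be distinct maximal ideals of a polynomial ring over $k$, whose residue degrees sum to at most $\tau$. The residues of a random polynomial modulo these ideals are independent and uniform.
\end{lem}
\begin{proof}
Consider the quotient by $\bigcap_i\mathfrak m_i$. The image of the polynomials of degree at most $j$ grows strictly with $j$ until it fills the quotient. It therefore fills it for $j=\tau-1$. Now use the Chinese remainder theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Suppose that the query size never exceeds $\tau=p^e$. We use inputs $\term f=(h_1^\tau,h_2^\tau)$ drawn from one of two distributions. Under $\mathcal D_1$, the $h_j$ are random bivariate polynomials. Under $\mathcal D_0$, we take $h_j=U_j(H)$ for random univariate $U_1,U_2$ and a random bivariate $H$. All random choices are independent. In both cases the degree of $\term f$ is at most $\tau^3$.

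\emph{The promise.} For these inputs $M_e=L$, and $r_e$ is the rank of the Jacobian of $(h_1,h_2)$. Under $\mathcal D_1$, this Jacobian is invertible at the origin, except with probability $2/q$. Then $r_e=r=2$. Under $\mathcal D_0$, we always have $r\le1$. The derivative $\partial_{x_1}h_1(0)=U_1'(H(0))\,\partial_{x_1}H(0)$ is nonzero, except with probability $2/q$. Then $r_e=r=1$. In both cases Lemma \ref{lem:sep} gives $t(\term f)\le\tau$. So the probabilities that the algorithm answers ``independent'' under the two distributions differ by at least $1/3-4/q$.

\emph{The queries.} Let $R$ be an algebra used in a query, with nilradical $\mathfrak n$. Since $\dim R\le\tau$, we have $\mathfrak n^\tau=0$. So the map $y\mapsto y^\tau$ on $R$ factors through $R/\mathfrak n$. The answer is therefore determined by the residues of $h_1,h_2$ modulo the kernel of the evaluation map $k[\term x]\to R/\mathfrak n$. This kernel is an intersection of maximal ideals whose residue degrees sum to at most $\dim R$.

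We may thus assume that the algorithm adaptively names distinct maximal ideals $\mathfrak m_1,\mathfrak m_2,\dots$ and learns $h_1,h_2$ modulo each. The residue fields $k_1,k_2,\dots$ have total degree at most $\tau$. Under $\mathcal D_1$, each answer is uniform given the past, by Lemma \ref{lem:interp}.

Under $\mathcal D_0$, the residue $\theta_i:=H\bmod\mathfrak m_i$ is uniform in $k_i$, given $U_1,U_2$ and the earlier residues. Call step $i$ \emph{bad} if $k(\theta_i)\ne k_i$, or if $\theta_i$ has the same minimal polynomial as an earlier $\theta_{i'}$. The first event has probability at most $2/q$, by counting elements of proper subfields. The second has probability at most $\tau/q$. So a bad step occurs with probability at most $\tau(\tau+2)/q\le1/50$.

Until a bad step occurs, the minimal polynomials of the $\theta_i$ are distinct and have total degree at most $\tau$. Lemma \ref{lem:interp}, applied to $U_1$ and $U_2$, then shows that the answer $(U_1(\theta_i),U_2(\theta_i))$ is uniform in $k_i^2$ given the past. Hence the two distributions of transcripts have statistical distance at most $1/50$. This is less than $1/3-4/q$, a contradiction.
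\end{proof}

\section{Identity testing: Proving Theorem \ref{thm:hitting}}\label{sec:hitting}

Let $k=\overline{\F}_p$. Its ring of Witt vectors $\W(k)$ is a discrete valuation ring of characteristic zero, with uniformizer $p$ and residue field $k$. For $\alpha\in\N^n$, let $v_p(\alpha)$ be the least $p$-adic valuation of an entry, with $v_p(0)=\infty$. We use the following result.

\begin{thm}[Witt-Jacobian criterion {\cite[Theorem 1]{MSS14}}]\label{thm:wj}
Let $f_1,\dots,f_h\in k[\term x]$ have degree at most $\delta$, let $g_j\in\W(k)[\term x]$ lift $f_j$, and let $\ell\ge\lfloor h\log_p\delta\rfloor$. For $I\subseteq[n]$ of size $h$, put
\[
W_I:=(g_1\cdots g_h)^{p^\ell-1}\cdot\det(x_c\,\partial_{x_c}g_j)_{j\in[h],\,c\in I}.
\]
The $f_j$ are algebraically independent if and only if, for some $I$ and some $\alpha$, the coefficient of $\term x^\alpha$ in $W_I$ has valuation at most $\min\{v_p(\alpha),\ell\}$.
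\end{thm}

Only $W_I\bmod p^{\ell+1}$ matters here, and it is much sparser than $W_I$.

\begin{lem}[Few carries]\label{lem:carries}
If $g\in\W(k)[\term x]$ is $s$-sparse, then $g^{p^\ell-1}\bmod p^{\ell+1}$ has at most $(5s)^{2(p-1)\ell}$ terms.
\end{lem}
\begin{proof}
Assume $\ell\ge1$, and put $B:=2(p-1)\ell$. Let $\varsigma$ denote the sum of digits in base $p$. In the multinomial expansion, Legendre's formula gives
\[
v_p\binom{p^\ell-1}{i_1,\dots,i_s}=\frac{\varsigma(i_1)+\dots+\varsigma(i_s)}{p-1}-\ell .
\]
So a summand survives modulo $p^{\ell+1}$ only if $\sum_j\varsigma(i_j)\le B$. The tuple $(i_1,\dots,i_s)$ is determined by its $s\ell$ digits. The number of surviving summands is therefore at most
\[
\binom{s\ell+B}{B}\le\bigl(3(1+s\ell/B)\bigr)^B\le(5s)^B.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hitting}]
Put
\[
\ell:=\lfloor r\log_p\delta\rfloor,\qquad S:=s^r(5s)^{2r(p-1)\ell},\qquad D:=r\delta^{r+1}.
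\]
Klivans and Spielman \cite{KS01} construct a hitting-set $\cH_0\subset k^n$ for the $S$-sparse polynomials of degree at most $D$ in time $\poly(n,S,D)$, given polynomially many field elements. Fix $\Gamma\subset k$ of size $d+1$. A finite field large enough for both purposes can be found by exhaustive search. Let $\cH$ consist of all points obtained from a point of $\cH_0$ by overwriting at most $r$ coordinates with elements of $\Gamma$. This construction takes the stated time.

Let $f_1,\dots,f_h$ be a transcendence basis of $\term f$, where $h\le r$. If $h=0$, then $C(\term f)$ is constant and we are done. Otherwise choose lifts $g_j$ with the same supports as the $f_j$, and take $I$ and $\alpha$ from Theorem \ref{thm:wj}.

The determinant in $W_I$ is multilinear in the $g_j$, and it sends a tuple of monomials to a multiple of their product. So it has at most $s^h$ terms. By Lemma \ref{lem:carries}, $W_I\bmod p^{\ell+1}$ has at most $S$ terms. Also $\deg W_I\le h\delta p^\ell\le D$.

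Let $\alpha'$ be the restriction of $\alpha$ to $I$. Let $w$ be the coefficient of $\term x_I^{\alpha'}$ in $W_I$, a polynomial in the variables outside $I$. Let $p^\kappa$ be the largest power of $p$ dividing $w$. Then
\[
\kappa\le\min\{v_p(\alpha),\ell\}\le\min\{v_p(\alpha'),\ell\}.
\]
The polynomial $p^{-\kappa}w\bmod p$ is nonzero and has degree at most $D$. It is $S$-sparse because $\kappa\le\ell$. Hence it is nonzero at some point of $\cH_0$. Let $\term c$ be the part of that point outside $I$, and let $\tilde{\term c}$ be a lift to $\W(k)$. Then $w(\tilde{\term c})$ has valuation exactly $\kappa$.

The polynomial $W_I(\term x_I,\tilde{\term c})$ is the Witt-Jacobian of the $g_j(\term x_I,\tilde{\term c})$. By Theorem \ref{thm:wj}, the polynomials $f_j(\term x_I,\term c)$, $j\in[h]$, are independent. So substituting $\term c$ preserves the transcendence degree of the domain $k[\term f]$. A quotient by a nonzero prime ideal has smaller transcendence degree, so the substitution is injective on $k[\term f]$ (cf.\ \cite{BMS13}). Thus $C(\term f)(\term x_I,\term c)$ is a nonzero polynomial of degree at most $d$. It is nonzero somewhere on $\Gamma^I$, which gives the required point of $\cH$.
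\end{proof}

\section{Discussion}\label{sec:discussion}

We have not settled whether algebraic independence over a finite field can be decided in randomized polynomial time. For unrestricted $t$, the class bound of \cite{FS26} is still the best we know. Theorem \ref{thm:criterion}(c) locates the remaining difficulty. A large rank deficiency disappears quickly, but a deficiency of one can persist for $r\log_p\delta$ rounds, as in Remark \ref{rem:sharp}. By Theorem \ref{thm:lower}, a polynomial-time algorithm for circuits of exponential degree would have to exploit their small size.

Two smaller questions remain. Our test can err on both sides, since a special point may create false pivots. Can the error be made one-sided at the same cost? Also, Theorem \ref{thm:hitting} deteriorates as $p$ grows, while the classical Jacobian is guaranteed to work only for $p>\delta^r$. Are there quasi-polynomial hitting-sets for the characteristics in between?

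\end{document}
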